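# Every smooth Stokes wave is transversely unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth Stokes wave, of any amplitude and on water of any finite or infinite depth, is spectrally and nonlinearly unstable as a solution of the three-dimensional gravity water wave equations. Growing modes exist for every longitudinal Floquet exponent. They also exist for all large transverse wave numbers outside a sparse discrete set. The proof uses no expansion in the amplitude and no computer assistance. We continue the coupling coefficient of a high-order resonance to complex frequencies, where it is governed by a turning point near the crest and can be bounded from below.

## 1. Introduction

### 1.1 Setting

In a frame moving with speed $c>0$, irrotational gravity waves on the domain $-h<z<\eta(t,x,y)$, with $0<h\le\infty$, satisfy

$$
\eta_t=c\eta_x+G(\eta)\psi,\qquad 
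\psi_t=c\psi_x-g\eta-\tfrac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .\tag{1.1}
$$

Here $g>0$ and $G(\eta)$ is the Dirichlet–Neumann operator.

A **Stokes wave** is a smooth, periodic, $y$-independent stationary solution $U_*=(\eta_*,\psi_*)$ whose profile is even and attains its maximum exactly once per period, at $x=0$. This covers every classical Stokes wave except the limiting wave with a corner. In particular it covers the global branches of [KN, AT]. We scale so that the period is $2\pi$ and $c=1$.

Let $(V_*,B_*)$ be the fluid velocity on the surface, and put $p=1-V_*$ and $a=g-pB_*'$. In the unknowns $\zeta=\delta\eta$ and $\varphi=\delta\psi-B_*\delta\eta$, the linearization of (1.1) is [La, CNS1]

$$
\zeta_t=\partial_x(p\zeta)+G(\eta_*)\varphi,\qquad \varphi_t=-a\zeta+p\,\partial_x\varphi .\tag{1.2}
$$

A pair $(\alpha,\mu)\in(0,\infty)\times\mathbb R$ is **unstable** if (1.2) has a nonzero solution $e^{\lambda t+i\alpha y+i\mu x}\,w(x)$ with $w$ smooth and $2\pi$-periodic and $\operatorname{Re}\lambda>0$. This depends only on $\mu$ modulo $1$.

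### 1.2 Previous results

The following results all require sufficiently small amplitude.

- **Longitudinal perturbations.** The Benjamin–Feir instability was proved by Bridges and Mielke [BM] and by Nguyen and Strauss [NS], and described fully by Berti, Maspero and Ventura [BMV1]. High-frequency instabilities were proved in [HY, BCMV].
- **Transverse perturbations with $\mu=0$.** Creedon, Nguyen and Strauss proved the instability found numerically by McLean [Mc], first in deep water [CNS1] and then for all but finitely many depths [CNS2].
- **Oblique perturbations.** Jiao, Rodrigues, Sun and Yang [JRSY] proved instability in every finite depth. In deep water, Berti, Maspero and Radakovic [BMR] described the unstable regions along the second and third McLean resonance curves and gave a criterion for the higher ones.
- **Nonlinear instability.** Chen and Su [CS] proved nonlinear modulational instability in two-dimensional deep water.

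For steep waves, [DP, DMP] give bifurcation criteria and normal forms near special points of the deep-water branch, under structural hypotheses that are checked numerically. The large-amplitude problem is listed as open in [JRSY] and [Be].

### 1.3 New results

**Theorem 1.** Every Stokes wave, in any depth $0<h\le\infty$, has an open set $\mathcal U$ of unstable pairs with the following properties.

**(a)** For every $\mu\in\mathbb R$, the set $\{\alpha:(\alpha,\mu)\in\mathcal U\}$ is unbounded.

**(b)** There are $\alpha_*,C>0$ such that, for every $R>\alpha_*$, all but at most $C\sqrt R$ of the numbers $\alpha\in[\alpha_*,R]$ satisfy $(\alpha,\mu)\in\mathcal U$ for some $\mu$.

Part (a) with $\mu=0$ extends the existence of the growing modes of [CNS1, CNS2] to all amplitudes and all depths. Part (b) implies instability in a channel of any width $L$, however narrow, because the channel modes $\cos\alpha y$ have $\alpha\in(\pi/L)\mathbb N$.

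Theorem 1 follows from the next result. The curves in it are finite-amplitude counterparts of McLean's curves of order $2n$. The positive function $K(i\vartheta)$ is defined in (4.1), and $\tau_0$ is the mean of $1/p$.

**Theorem 2.** Fix a Stokes wave and $A>0$. There are $c,C>0$ such that for every sufficiently large $n\in\frac12\mathbb N$ there is a real-analytic curve

$$
\alpha_n(\vartheta)=\frac{n^2}{K(i\vartheta)^2}+O(1),\qquad \mu_n(\vartheta)=\tau_0\,\vartheta\,\alpha_n(\vartheta)+n+O(1),\qquad |\vartheta|\le A,
$$

with the following property. For all but at most $Cn$ values of $\vartheta$, the pair $(\alpha_n(\vartheta),\mu_n(\vartheta))$ and all nearby pairs are unstable. The eigenvalues constructed on the curve satisfy $\lambda=i\vartheta\alpha_n+O(e^{-cn})$, and the supremum of their real parts is at least $e^{-Cn}$.

For the nonlinear result, consider a torus $\mathbb T=(\mathbb R/2\pi N\mathbb Z)\times(\mathbb R/L\mathbb Z)$ on which (1.2) has a growing mode. By Theorem 1, such tori exist with $N=1$ and arbitrarily small $L$. They also exist for every $L$ and suitable $N$. Put $\mathbf H^s=H^s(\mathbb T)^2$. Let $\mathcal M$ be the orbit of $U_*$ under translations and the addition of constants to $\psi$.

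**Theorem 3.** For every Stokes wave and every such torus there are $s_1,\varepsilon_0,C>0$ and a smooth $U_1$ with the following property. For small $\varepsilon>0$, no solution $U\in C([0,C\log\frac1\varepsilon];\mathbf H^{s_1})$ of (1.1) with $U(0)=U_*+\varepsilon U_1$ stays within $\mathbf H^{s_1}$-distance $\varepsilon_0$ of $\mathcal M$.

The Cauchy problem is locally well posed for such data [ABZ]. So every Stokes wave is nonlinearly orbitally unstable.

All constants depend on the wave. We do not claim that our modes are the fastest growing ones, and we prove nothing about purely two-dimensional perturbations.

### 1.4 Idea of the proof

For $\lambda=\theta\alpha$ and large $\alpha$, the eigenvalue problem is a nonlocal perturbation of a Hill equation. Instability occurs when a coefficient $r_n(\theta)$, which couples two resonant modes, is nonzero at an imaginary $\theta$. This coefficient is exponentially small, and the complex singularities of the wave, which would be needed to compute it, are not known explicitly.

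We therefore continue $r_n$ analytically to a *real* value $\theta_1$ just below the relative fluid speed at the crest. The symbol of the Dirichlet–Neumann operator then has a branch point as close to the crest as we like. Its effect on $r_n(\theta_1)$ is universal and nonzero. Jensen's formula then bounds the number of zeros of $r_n$ on the imaginary axis.

Several ingredients have precedents. Conformal flattening is used as in [CNS1]. Testing an analytic coupling coefficient at one point of a McLean curve appears, at small amplitude, in [BMR]. For Hill's equation, complex turning points are used in [WK, Gr], the two-mode reduction in [Po], and one-sided potentials in [Ga]. The weighted estimates are of Agmon type [Ag].

Below, $c$ and $C$ denote positive constants, and $X\asymp X'$ means $cX\le X'\le CX$.

## 2. The steady flow

Write $\eta=\eta_*$ and let $S$ be its graph. Let $\phi_*$ be the velocity potential, $u=x-\phi_*$, and $v$ the harmonic conjugate of $u$. The steady equations say that $v$ is constant on $S$, say $v=0$, and that the pressure

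$$P=\tfrac12-\tfrac12|\nabla u|^2-gz$$

vanishes on $S$.

If $h<\infty$, then $v=-d$ on the bottom, and $d>0$ because $v_z=u_x$ has mean $1$ there. If $h=\infty$, then $v-z$ is bounded and we put $d=\infty$. By Hopf's lemma and the maximum principle, $u_x=v_z\ge c$ in the fluid. Hence $u+iv$ maps the fluid conformally onto the strip $-d<v<0$. The function $v$ is even in $x$, and we normalize $u$ to be odd.

The inverse map $Z=x+iz$ extends holomorphically across the boundary, by Lewy's theorem [Le] at the surface and by reflection at the bottom. Put

$$J(u,v)=|Z'(u+iv)|^2,\qquad j(u)=J(u,0).$$

These functions are even and $2\pi$-periodic in $u$. The formula $J=Z'(u+iv)\overline{Z'(\bar u+iv)}$ extends them holomorphically to a strip $|\operatorname{Im}u|\le\ell_0$, with all derivatives bounded.

**Lemma 2.1.** The functions $p$ and $a$ are positive. In each period, $p$ has a unique minimum point and $j$ has a unique maximum point. Both are at the crest and both are nondegenerate. With $\theta_0=p(0)$ we have $\theta_0^2j(0)=1$.

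*Proof.* On $S$ we have $u_x=p>0$, $u_z=p\eta'=-B_*$ and $\nabla u\cdot\nabla=p\,d/dx$. Hence $P_z=-a$ and $P_x=-pp'$ there. Since $P=0$ on $S$,

$$pp'=-a\eta',\qquad 1/j=p^2(1+\eta'^2)=1-2g\eta. \tag{2.1}$$

The pressure is superharmonic. Either $P_z=-g$ on the bottom, or $P\to\infty$ with depth. So $P>0$ in the fluid, and $a>0$ by Hopf's lemma.

At a minimum point of $p$, (2.1) gives $\eta'=0$ and $p^2=1-2g\eta$. So that point is a highest crest. The harmonic function $u_x$ is nonconstant and bounded, and satisfies the Neumann condition on the bottom if there is one. Its minimum over the fluid is therefore attained at the crest. Hopf's lemma gives $0>u_{xz}=p\eta''$ there. The rest follows from (2.1). ∎

Put $\tau(u)=\int_0^u j$. Along $S$ we have $du/dx=1/(pj)$. So $d\tau=dx/p$ and $\tau(2\pi)=2\pi\tau_0$.

Seek a solution of (1.2) proportional to $e^{\lambda t+i\alpha y}$, and eliminate $\zeta=-a^{-1}(\lambda-p\partial_x)\varphi$. In the variables $(u,v)$ we obtain

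$$
(\partial_u-\lambda j)\,m\,(\partial_u-\lambda j)\varphi+\Phi_v|_{v=0}=0,\qquad m=\frac{p}{aj}. \tag{2.2}
$$

Here $\Delta\Phi=\alpha^2J\Phi$ and $\Phi|_{v=0}=\varphi$, with the Neumann condition at $v=-d$, or decay if $d=\infty$.

The function $m$ is positive, even and analytic. We shrink $\ell_0$ so that $m$ and $j$ are holomorphic with positive real part on $|\operatorname{Im}u|\le\ell_0$. Since $\varphi\mapsto\Phi_v|_{v=0}$ has order one, weak Floquet solutions of (2.2) are smooth and give solutions of (1.2).

Write $\langle v\rangle=\min(1,|v|)$.

**Lemma 2.2.** There is a real function $W(\sigma,v)$ on the strip, bounded with all its derivatives, odd and $2\pi$-periodic in $\sigma$, such that $W(\sigma,0)=0$ and

$$
\mathcal E_0:=J(\sigma,v)-(\theta_0j(\sigma)+W_\sigma)^2-W_v^2\ \ge\ c_0(\sigma^2+\langle v\rangle)\qquad(|\sigma|\le\pi)\tag{2.3}
$$

for some $c_0>0$. In particular, $|W_\sigma|\le C\langle v\rangle$ and $|W_v|+|W_{vv}|\le C|\sigma|$.

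*Proof.* Let $\tilde\tau(x)=\int_0^x p^{-1}-\tau_0x$, which is odd and periodic. Put

$$\chi=e^{\epsilon(z-\eta(x))},\qquad w=\theta_0(\tau_0x+\chi\tilde\tau).$$

Then

$$
\nabla_{x,z}w=(1-\chi)\,(\theta_0\tau_0,\,0)+\chi\,\theta_0\,(p^{-1}-\epsilon\eta'\tilde\tau,\ \epsilon\tilde\tau).
$$

By Lemma 2.1, $\theta_0\tau_0<1$ and $\theta_0/p\le1-cx^2$ for $|x|\le\pi$. Also $\eta'\tilde\tau$ and $\tilde\tau^2$ are $O(x^2)$. For small fixed $\epsilon>0$ we get

$$1-|\nabla w|\ge c(1-\chi)+c\chi x^2.$$

Regard $w$ as a function of $(u,v)$ and set $W=w-\theta_0\tau(u)$. Then $\mathcal E_0=J(1-|\nabla_{x,z}w|^2)$. Since $|x|\asymp|u|$ and $\eta(x)-z\asymp|v|$, (2.3) follows. ∎

## 3. The Dirichlet–Neumann operator on complex contours

A **contour** is a curve $\Gamma=\{u=\sigma+i\gamma(\sigma)\}$, where $\gamma$ is smooth and $2\pi$-periodic, $|\gamma|\le\ell_0$ and $|\gamma'|\le1$. Put $\beta=1+i\gamma'$, so that $du=\beta\,d\sigma$ and $\partial_u=\beta^{-1}\partial_\sigma$. All integrals are over one period, $|\sigma|\le\pi$. For $\theta\in\mathbb C$, let

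$$b(u)=\sqrt{j(u)-\theta^2j(u)^2}\qquad\text{(principal branch)}.$$

A family of pairs $(\theta,\Gamma)$ is **admissible** if $\theta$ is bounded, $\operatorname{Re}b>0$ on $\Gamma$, and the following hold for $|\sigma|\le\pi$ with uniform constants.

**(A1)** $|\sigma|+|\operatorname{Im}(\theta j)|\le C|b|$.

**(A2)** For some $\kappa\in[-1,1]$ depending on the pair,
$$
\mathcal E:=\operatorname{Re}(\beta J)-\big(\operatorname{Re}(\beta\theta j)+\kappa W_\sigma\big)^2-|\beta|^2\kappa^2W_v^2\ \ge\ c\,(|b|^2+\langle v\rangle).
$$

Here $J,j,b$ are evaluated at $u\in\Gamma$, and $W$ at $(\sigma,v)$. The number $b_{\min}=\min_\Gamma|b|$ may be arbitrarily small within the family.

A function has *multiplier* $\mathsf z$ if it is multiplied by $\mathsf z$ under $u\mapsto u+2\pi$. For $H^1$ functions $\Psi,\tilde\Psi$ on $\Gamma\times(-d,0)$ with multipliers $\mathsf z$ and $1/\mathsf z$, define the bilinear form

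$$
\mathcal B(\Psi,\tilde\Psi)=\iint\Big[(\Psi_u+\alpha\theta j\Psi)(\tilde\Psi_u-\alpha\theta j\tilde\Psi)+\Psi_v\tilde\Psi_v+\alpha^2J\Psi\tilde\Psi\Big]dv\,du .
$$

This is the Dirichlet form of $e^{\alpha\theta\tau}\Psi$ and $e^{-\alpha\theta\tau}\tilde\Psi$.

Suppose $\mathcal B$ is invertible on functions vanishing at $v=0$. Given boundary data $f,\tilde f\in H^1$, let $\Psi$ be the extension of $f$ that is $\mathcal B$-orthogonal to all such functions. Put $\Lambda(f,\tilde f)=\mathcal B(\Psi,\tilde\Psi)$, where $\tilde\Psi$ is any extension of $\tilde f$. This is the Dirichlet–Neumann form conjugated by $e^{\alpha\theta\tau}$.

**Proposition 3.1.** For each admissible family there is $\epsilon_0>0$ with the following property. Let $C_1\ge1$. Suppose that $\alpha\in\mathbb C$ has sufficiently large modulus and

$$
|\alpha|\,b_{\min}^5\ge C_1^{-1},\qquad|\arg\alpha|\le\epsilon_0b_{\min}^2,\qquad C_1^{-1}\le|\mathsf z|\le C_1. \tag{3.1}
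$$

Then $\Lambda$ is well defined, and

$$
\Big|\Lambda(f,\tilde f)-\int_\Gamma\Big[\alpha b f\tilde f+\frac{\theta j}{2b}(f\tilde f_u-f_u\tilde f)\Big]du\Big|\le C\,[f]\,[\tilde f],
$$

where

$$[f]^2=\int\Big(\frac{|f|^2}{|b|^{2}}+\frac{|f_u|^2}{|\alpha||b|^{3}}\Big)d\sigma .$$

The constant $C$ and the threshold for $|\alpha|$ depend only on the family and on $C_1$.

*Proof.* **Step 1: coercivity.** Put $\mathsf w=|\alpha|\kappa W+\frac{\sigma}{2\pi}\log|\mathsf z|$ and

$$\|\Theta\|_*^2=\iint\Big[|\nabla\Theta|^2+|\alpha|^2(|b|^2+\langle v\rangle)|\Theta|^2\Big]dv\,d\sigma .$$

We claim that

$$\operatorname{Re}\mathcal B(e^{\mathsf w}\Theta,e^{-\mathsf w}\bar\Theta)\ge c\|\Theta\|_*^2.\tag{3.2}$$

First let $\alpha>0$ and $|\mathsf z|=1$. For complex numbers $X,w,\Theta,q$ with $\operatorname{Re}q>0$,

$$
\operatorname{Re}\big[q(X+w\Theta)(\bar X-w\bar\Theta)\big]=\operatorname{Re}q\,\Big|X+i\frac{\operatorname{Im}(qw)}{\operatorname{Re}q}\Theta\Big|^2-\frac{|q|^2(\operatorname{Re}w)^2}{\operatorname{Re}q}|\Theta|^2 .
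$$

Apply this to the $\sigma$-derivatives with $q=1/\beta$ and $w=\alpha(\beta\theta j+\kappa W_\sigma)$. Apply it to the $v$-derivatives with $q=\beta$ and $w=\alpha\kappa W_v$. The left side of (3.2) becomes

$$
\iint\Big[|\beta|^{-2}|\Theta_\sigma+i\alpha A_1\Theta|^2+|\Theta_v+i\alpha A_2\Theta|^2+\alpha^2\mathcal E|\Theta|^2\Big]dv\,d\sigma,
$$

where $A_1=|\beta|^2\operatorname{Im}(\theta j+\kappa W_\sigma/\beta)$ and $A_2=\kappa\gamma'W_v$. By (A1) and Lemma 2.2, $A_1^2+A_2^2\le C(|b|^2+\langle v\rangle)$. So (A2) gives (3.2).

In the general case the integrand changes by at most

$$C(|\alpha||\arg\alpha|+\log C_1)\,|\Theta|\,(|\nabla\Theta|+|\alpha||\Theta|).$$

By (3.1), this is absorbed when $\epsilon_0$ is small and $|\alpha|$ is large. The Lax–Milgram lemma now shows that $\Lambda$ is well defined.

**Step 2: a boundary layer.** Since $\operatorname{Re}\beta=1$, every complex $X$ satisfies

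$$\operatorname{Re}(\beta X^2)\le(\operatorname{Re}(\beta X))^2,\qquad \operatorname{Re}(\beta X^2)\le|\beta|^2(\operatorname{Re}X)^2.$$

Using the first with $X=\theta j$ and the second with $X=b$, we see from (A2) at $v=0$ that

$$|\beta|^2\kappa^2W_v^2+c|b|^2\le\operatorname{Re}(\beta b^2)\le|\beta|^2(\operatorname{Re}b)^2 .$$

Hence $\operatorname{Re}b-|\kappa W_v(\sigma,0)|\ge c|b|$. Also $|W_{vv}|\le C|b|$. So for some fixed $v_0\in(0,d)$ we have $|\kappa W|\le(\operatorname{Re}b-c|b|)|v|$ when $|v|\le v_0$.

Let $\chi(v)$ be a cutoff supported in $|v|<v_0$ and equal to $1$ near $0$. Put

$$E=\chi(v)e^{\alpha b(u)v},\qquad E_1=-E_{vv}+\alpha^2(b^2+J-j)E,\qquad \mathsf e=e^{-|\mathsf w|-c|\alpha bv|}.$$

We have $|b_u|\le C/|b|$ and $|J-j|+|\chi'|+|\chi''|\le C|v|$. For small $c$ and $\epsilon_0$ it follows that

$$|E|\le C\mathsf e,\qquad|E_u|\le C|b|^{-2}\mathsf e,\qquad|E_1|\le C|\alpha||b|^{-1}\mathsf e.\tag{3.3}$$

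Split $\mathcal B=\mathcal B_0+\mathcal B_1+\mathcal B_2$, where

$$
\mathcal B_0=\iint\big[\Psi_v\tilde\Psi_v+\alpha^2(b^2+J-j)\Psi\tilde\Psi\big],\quad
\mathcal B_1=\alpha\theta\iint j(\Psi\tilde\Psi_u-\Psi_u\tilde\Psi),\quad
\mathcal B_2=\iint\Psi_u\tilde\Psi_u .
$$

Put $f^\sharp=|f_u|+|b|^{-2}|f|$. The first condition in (3.1) gives

$$\int\frac{(f^\sharp)^2}{|\alpha||b|^3}\,d\sigma\le C[f]^2.\tag{3.4}$$

Integrate by parts in $v$ in $\mathcal B_0$. Use (3.3) and $\int E^2dv=(2\alpha b)^{-1}+O(|\alpha b|^{-2})$. This gives

$$
\begin{aligned}
\mathcal B_0(fE,\tilde fE)&=\int\alpha bf\tilde f\,du+O\Big(\int|b|^{-2}|f\tilde f|\,d\sigma\Big),\\
\mathcal B_1(fE,\tilde fE)&=\int\frac{\theta j}{2b}(f\tilde f_u-f_u\tilde f)\,du+O\Big(\int\frac{f^\sharp\tilde f^\sharp}{|\alpha|}\,d\sigma\Big),\\
\mathcal B_2(fE,\tilde fE)&=O\Big(\int\frac{f^\sharp\tilde f^\sharp}{|\alpha b|}\,d\sigma\Big).
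\end{aligned}
$$

All three errors are $O([f][\tilde f])$.

**Step 3: the correction.** Let $\tilde\Xi$ vanish at $v=0$. Integrate by parts in $v$ in $\mathcal B_0$ and in $u$ in $\mathcal B_1$. By (3.3),

$$
|\mathcal B(fE,\tilde\Xi)|\le C\iint f^\sharp\,\mathsf e\,(|\alpha||\tilde\Xi|+|\tilde\Xi_u|)\,dv\,d\sigma\le C[f]\,\|e^{\mathsf w}\tilde\Xi\|_* .
$$

The last step uses Cauchy–Schwarz, (3.4), and $|\nabla\mathsf w|^2\le C|\alpha|^2(|b|^2+\langle v\rangle)$. In the same way, $|\mathcal B(\Xi,\tilde fE)|\le C[\tilde f]\,\|e^{-\mathsf w}\Xi\|_*$ when $\Xi$ vanishes at $v=0$.

Write the exact extension of $f$ as $fE-\Xi$. By (3.2), $\|e^{-\mathsf w}\Xi\|_*\le C[f]$. Therefore

$$\Lambda(f,\tilde f)=\mathcal B(fE,\tilde fE)-\mathcal B(\Xi,\tilde fE)=\mathcal B(fE,\tilde fE)+O([f][\tilde f]).\qquad∎$$

## 4. The Liouville variable

Define the following quantities, which depend on $\theta$:

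$$
K(\theta)=\frac1{2\pi}\int_0^{2\pi}\sqrt{\frac bm}\,du,\qquad \xi(u)=\frac1K\int_0^u\sqrt{\frac bm},\qquad \omega(u)=\int_0^u\frac{\theta j}{2mb},\tag{4.1}
$$

$$\rho=m\,\xi',\qquad V=\rho^{-1/2}\,\partial_\xi^2\rho^{1/2}.$$

Then $\xi(u+2\pi)=\xi(u)+2\pi$. Our contours will be the curves $\operatorname{Im}\xi=\text{const}$.

For small $\ell>0$, put

$$\theta_1=j(i\ell)^{-1/2}.$$

By Lemma 2.1, $0<\theta_1<\theta_0$. For $\theta=\theta_1$, the function $b^2$ has a simple zero at $u=i\ell$. The next lemma shows that the contours remain admissible all the way up to this turning point.

**Lemma 4.1.** Let $\ell$ be sufficiently small and $\theta=\theta_1$.

**(i)** $\xi$ is continuous and injective on $|\operatorname{Im}u|\le\ell$, and $\xi(i\ell)=iY$ with $Y>0$. Its inverse is holomorphic on $|\operatorname{Im}\xi|<Y$.

**(ii)** The curves $\{\operatorname{Im}\xi=Y'\}$, $0\le Y'<Y$, form an admissible family of contours.

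**(iii)** Let $\delta=\operatorname{dist}(\xi,\,iY+2\pi\mathbb Z)$. For $0\le\operatorname{Im}\xi<Y$,

$$|b|\asymp\delta^{2/5},\qquad V=V_0+O(\delta^{-6/5}),$$

where

$$V_0(\xi)=-\frac{9}{400\sin^2\frac{\xi-iY}2}=\frac9{100}\sum_{l\ge1}l\,e^{-lY}e^{-il\xi}.\tag{4.2}$$

*Proof.* In the proofs of (i) and (ii), constants are independent of $\ell$. By symmetry it suffices to consider $u=\sigma+i\gamma$ with $0<\sigma\le\pi$ and $0\le\gamma\le\ell$.

**(i)** By Lemma 2.1 and the evenness of $j$,

$$1-\theta_1^2j=(u^2+\ell^2)\,q_\ell(u),\qquad \xi'=(u^2+\ell^2)^{1/4}H_\ell(u).$$

Here $q_\ell$ and $H_\ell$ are even, holomorphic on a fixed neighbourhood of $[-\pi,\pi]$, and positive on that interval, with uniform upper and lower bounds. Moreover $q_\ell=q_0+O(\ell^2)$, where $q_0=(1-\theta_0^2j)/u^2$.

Since $H_\ell$ is positive on both axes, $|\arg H_\ell|\le C\sigma\gamma$. Directly,

$$\frac{\sigma\gamma}{\sigma^2+\ell^2}\le\arg(u^2+\ell^2)\le\min\Big(\frac{2\gamma}\sigma,\frac\pi2\Big).$$

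Thus $|\arg\xi'|\le\pi/8+C\ell$. For a small fixed $\sigma_0$ and all $\ell\le\sigma_0$, we also get

$$0\le\arg\xi'\le\frac{3\gamma}{4\sigma}\quad(\sigma\le\sigma_0),\qquad|\arg\xi'|\le C\ell\quad(\sigma\ge\sigma_0).\tag{4.3}$$

In particular, $\operatorname{Re}\xi'>0$ except at the turning points. So $\xi$ is injective on the strip, and $\operatorname{Im}\xi$ increases with $\gamma$. Integration along the imaginary axis gives $\xi(i\ell)=iY$ with $Y\asymp\ell^{3/2}$.

We claim that $\operatorname{Im}\xi(\sigma+i\ell)\ge Y$. For $\sigma\le\sigma_0$ this holds because $\operatorname{Im}\xi'\ge0$, by (4.3). For $\sigma\ge\sigma_0$, vertical integration gives $\operatorname{Im}\xi(\sigma+i\ell)\ge c\ell>Y$.

Hence each level set $\operatorname{Im}\xi=Y'\in[0,Y)$ is a smooth periodic graph with $0\le\gamma<\ell$ and $\gamma'=-\tan\arg\xi'$. It is mapped onto the whole horizontal line. This proves (i).

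**(ii)** On these graphs $|\gamma'|\le\frac12$. By (4.3), $0\le-\sigma\gamma'\le\gamma$ for $\sigma\le\sigma_0$, and $|\gamma'|\le C\ell$ for $\sigma\ge\sigma_0$. Put

$$D=\operatorname{Re}[\beta(u^2+\ell^2)]=\sigma^2+\ell^2-\gamma^2-2\sigma\gamma\gamma' .$$

Since $\arg\beta=-\arg\xi'$, the argument of $\beta(u^2+\ell^2)$ is at most $3\pi/8+C\ell$ in modulus. Together these facts give

$$D\ge\tfrac13|u^2+\ell^2|\asymp|b|^2,\qquad|\beta|^2\sigma^2\le(1+C\ell)D,\qquad|\sigma\gamma'|\le C\ell.\tag{4.4}$$

Condition (A1) holds because $\sigma^2\le|u^2+\ell^2|$ and $|\operatorname{Im}(\theta_1^2j)|\le|1-\theta_1^2j|$.

We verify (A2) with $\kappa=1$. The function

$$e_0(\sigma)=\frac{\mathcal E_0(\sigma,0)}{\sigma^2}=j(\sigma)q_0(\sigma)-\frac{W_v(\sigma,0)^2}{\sigma^2}$$

takes values in $[c_0,C]$. Since $\operatorname{Re}\beta=1$, (4.4) gives

$$
\mathcal E(\sigma,0)=\operatorname{Re}(\beta j)\operatorname{Re}\big(\beta(1-\theta_1^2j)\big)-|\beta|^2W_v^2\ \ge\ De_0-C\ell D .
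$$

As $D-\sigma^2\ge-C\ell D$, it follows that

$$(\mathcal E-\mathcal E_0)(\sigma,0)\ge c_0(D-\sigma^2)-C\ell D.\tag{4.5}$$

For the dependence on $v$, we use the estimates

$$
\begin{gathered}
\operatorname{Re}\big[\beta(J(u,v)-j(u))\big]=J(\sigma,v)-j(\sigma)+O(\ell\langle v\rangle),\\
\operatorname{Re}(\beta\theta_1j(u))=\theta_0j(\sigma)+O(\ell),\qquad W_\sigma=O(\langle v\rangle),\\
\gamma'^2\,\big|W_v(\sigma,v)^2-W_v(\sigma,0)^2\big|\le C\gamma'^2\sigma^2\langle v\rangle\le C\ell^2\langle v\rangle .
\end{gathered}
$$

They show that $(\mathcal E-\mathcal E_0)(\sigma,v)=(\mathcal E-\mathcal E_0)(\sigma,0)+O(\ell\langle v\rangle)$. With (2.3) and (4.5), we obtain

$$\mathcal E\ge(c_0-C\ell)(D+\langle v\rangle).$$

For small $\ell$ this is (A2). From now on $\ell$ is fixed.

**(iii)** Near $u=i\ell$,

$$b=(u-i\ell)^{1/2}h_1(u),\qquad \xi-iY=(u-i\ell)^{5/4}h_2(u),\qquad\rho^{1/2}=(\xi-iY)^{1/10}h_3(u),$$

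where the $h_i$ are holomorphic and nonzero at $i\ell$. Hence $|b|\asymp\delta^{2/5}$, $\partial_\xi u=O(\delta^{-1/5})$ and $\partial_\xi^2u=O(\delta^{-6/5})$. Therefore

$$V=\tfrac1{10}\big(\tfrac1{10}-1\big)(\xi-iY)^{-2}+O(\delta^{-6/5})=V_0+O(\delta^{-6/5}).$$

Away from the turning points, the estimates follow from compactness and the injectivity of $\xi$. ∎

We also need contours for $\theta$ near the set

$$\mathcal K=[0,\theta_1]\cup[-iA,iA].$$

For $\theta\in\mathcal K$ and $\Gamma=\mathbb R$ we have $b\ge c>0$ and $K>0$. With $\kappa=\operatorname{Re}\theta/\theta_0$,

$$\mathcal E=(1-\kappa^2)J+\kappa^2\mathcal E_0\ge c.$$

These strict inequalities persist under small perturbations. So there is a simply connected neighbourhood $\mathcal O$ of $\mathcal K$, and $\epsilon>0$, such that:

- the inverse of $\xi$ is jointly holomorphic for $\theta\in\mathcal O$ and $|\operatorname{Im}\xi|<\epsilon$;
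- the corresponding curves $\operatorname{Im}\xi=\text{const}$ form an admissible family, with $b_{\min}\ge c$.

Let $\epsilon_0$ be the constant of Proposition 3.1 for this family. We shrink $\mathcal O$ so that $|\arg K^{-2}|\le\frac12\epsilon_0b_{\min}^2$ throughout.

## 5. Reduction to a two-by-two matrix

Let $n\in\frac12\mathbb N$ be large. For complex $s,\nu$ with $|s|,|\nu|<\frac14$, put

$$k=n+s,\qquad\alpha=k^2/K(\theta)^2 .$$

We work on the contour $\xi=t+\varsigma$, $t\in\mathbb R$. In Sections 5–7, $t$ denotes this parameter, and a dot denotes $\partial_t$. There are two parameter ranges.

- **Regular range:** $\theta\in\mathcal O$ and $|\operatorname{Im}\varsigma|<\epsilon$.
- **Singular range:** $\theta=\theta_1$ and $0\le\operatorname{Im}\varsigma\le Y-M/n$. The constant $M\ge1$ will be fixed in Section 6.

In both ranges $|\alpha|\asymp n^2$ and $b_{\min}\ge cn^{-2/5}$. In the singular range $\arg\alpha=O(1/n)$. So the conditions on $\alpha$ in (3.1) hold, with constants independent of $M$.

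Let $H_n$ be the space of $H^1_{\rm loc}$ functions with $F(t+2\pi)=(-1)^{2n}F(t)$. It has the basis $e_l=e^{ilt}$, $l\in n+\mathbb Z$. We identify bilinear forms on $H_n$ with operators $H_n\to H_n'$ through $\langle F,\tilde F\rangle=\frac1{2\pi}\int F\tilde F\,dt$. For a positive periodic weight $\varpi$, put

$$\|F\|_\varpi^2=\int\varpi\,(|F|^2+n^{-2}|\dot F|^2)\,dt .$$

Operator norms refer to this norm and its dual.

For $F,\tilde F\in H_n$, define

$$f=e^{\omega+i\nu\xi}\rho^{-1/2}F,\qquad\tilde f=e^{-\omega-i\nu\xi}\rho^{-1/2}\tilde F,$$

$$\langle TF,\tilde F\rangle=\frac1{2\pi}\Big(\Lambda(f,\tilde f)-\int_\Gamma mf_u\tilde f_u\,du\Big).\tag{5.1}$$

The multiplier of $f$ is bounded above and below, so Proposition 3.1 applies. When $\theta$ is imaginary, $s,\nu$ are real and $\varsigma=0$, the equation $TF=0$ is the weak form of (2.2) with $\lambda=\theta\alpha$ and $\varphi=e^{\lambda\tau}f$.

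**Lemma 5.1.** In both ranges $T=T_0+P$, where $T_0e_l=(k^2-(l+\nu)^2)e_l$, $P=-V+R$, and

$$|\langle RF,\tilde F\rangle|\le C\|F\|_{|b|^{-3}}\|\tilde F\|_{|b|^{-3}} .$$

The operator $T$ is holomorphic in $(s,\nu,\varsigma)$, and also in $\theta$ in the regular range. A real shift of $\varsigma$ conjugates $T$ by the same shift of $t$.

*Proof.* Insert Proposition 3.1 into (5.1). Since $m\omega'=\theta j/(2b)$, the factors $e^{\pm\omega}$ cancel the first-order term. They leave a zero-order term $-m\omega'^2f\tilde f$, and $m\omega'^2=O(|b|^{-2})$.

For $f_1=e^{-\omega}f$ and $\tilde f_1=e^\omega\tilde f$, the main part is

$$\int\big(-m\,\partial_uf_1\,\partial_u\tilde f_1+\alpha bf_1\tilde f_1\big)du=\int\rho\,\big(-\partial_\xi f_1\,\partial_\xi\tilde f_1+k^2f_1\tilde f_1\big)d\xi .$$

After one integration by parts, this equals $2\pi\langle(T_0-V)F,\tilde F\rangle$.

The remainder is $O([f][\tilde f])$. The function $\omega$ is bounded on one period, because $1/b$ is integrable at the turning point. Hence

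$$|f|\asymp|b|^{-1/4}|F|,\qquad|f_u|\le C\big(|b|^{1/4}|\dot F|+|b|^{-9/4}|F|\big),\qquad d\sigma\asymp|b|^{-1/2}dt .$$

Since $|\alpha||b|^5\ge c$, these give $[f]\le C\|F\|_{|b|^{-3}}$. The same holds for $\tilde f$.

Finally, make the same substitution in $\mathcal B$, using $(t,v)$ as coordinates. We obtain bounded forms on a fixed $H^1$ space. Their coefficients are holomorphic in the parameters and involve $t$ and $\varsigma$ only through $t+\varsigma$. These forms are invertible on functions vanishing at $v=0$. So $\Lambda$, and hence $T$, is holomorphic and has the stated shift property. ∎

Let $\Pi$ be the Fourier projection onto $\operatorname{span}(e_n,e_{-n})$. Let $Q$ be the inverse of $T_0$ on the other modes, extended by zero on the range of $\Pi$.

**Lemma 5.2.** For every weight $\varpi$,

$$\|Q\|\le C\Big(\frac1n\int\varpi+\frac1{n^2}\sup\varpi\Big),$$

with an absolute constant $C$.

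*Proof.* Let $q_l$ be the Fourier multiplier of $Q$. Put $q_l^\pm=(k\pm(l+\nu))^{-1}$ for $l\ne n,-n$, and $q_l^\pm=0$ otherwise. The convolution kernels of $q^\pm$ are uniformly bounded. Indeed, after a shift of index, they differ from the sawtooth series $\pm\sum_{l\in\mathbb Z\setminus0}e^{ilt}/l$ by series with bounded absolute sum. For $l\ne\pm n$,

$$q_l=\frac{q_l^++q_l^-}{2k},\qquad(l+\nu)q_l=\frac{q_l^--q_l^+}2,\qquad(l+\nu)^2q_l=k^2q_l-1 .$$

So $Q$, $n^{-1}\partial_tQ$ and $n^{-2}(\partial_t^2Q-1)$ all have kernels bounded by $C/n$.

A functional of dual norm one can be written as $\varpi F_0+n^{-1}\partial_t(\varpi F_1)$ with $\int\varpi|F_i|^2\le C$. Then $\|\varpi F_i\|_{L^1}\le C(\int\varpi)^{1/2}$. The bounded kernels contribute $Cn^{-1}\int\varpi$. The remaining term $n^{-2}\varpi F_1$ contributes $Cn^{-2}\sup\varpi$. ∎

Whenever $\|Q\|\|P\|\le\frac12$ for some weight, define

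$$\mathbf M=\frac1{2n}\,\Pi\big(T_0+P(1+QP)^{-1}\big)\Pi .\tag{5.2}$$

This is a matrix in the basis $e_n,e_{-n}$, and it does not depend on the weight. The operator $T$ is invertible exactly when $\mathbf M$ is. If $\mathbf MF_0=0$, then $F=(1+QP)^{-1}F_0$ solves $TF=0$, and $\Pi F=F_0$.

Let $\mathbf M_{-+}$ be the coefficient of $e_{-n}$ in $\mathbf Me_n$. Then

$$\mathbf M_{-+}(\varsigma)=e^{-2in\varsigma}\,\mathbf M_{-+}(0).\tag{5.3}$$

For real $\varsigma$ this follows from the shift property. It extends by analyticity to any strip about the real axis on which $\mathbf M$ is defined.

In the regular range take $\varpi=1$. Then $\|P\|\le C$ and $\|Q\|\le C/n$, so

$$\mathbf M=\begin{pmatrix}s-\nu&0\\0&s+\nu\end{pmatrix}+O(1/n).$$

Set $\varsigma=0$. By Cauchy's estimates and the contraction principle, both diagonal entries vanish at a unique point of $\{|s|,|\nu|\le\frac18\}$. This point,

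$$(s_n(\theta),\nu_n(\theta))=O(1/n),$$

is holomorphic in $\theta\in\mathcal O$. Define the **coupling coefficient**

$$r_n(\theta)=\mathbf M_{-+}\quad\text{at }s=s_n(\theta),\ \nu=\nu_n(\theta),\ \varsigma=0 .$$

It is holomorphic on $\mathcal O$. Taking $\varsigma=i\epsilon/2$ in (5.3) gives, for large $n$,

$$|r_n|\le e^{-\epsilon n}\quad\text{on }\mathcal O.\tag{5.4}$$

## 6. The coupling coefficient is not identically zero

**Proposition 6.1.** For all large $n$, $\ |r_n(\theta_1)|\ge\frac1{20}e^{-2nY}$.

*Proof.* Fix $\theta=\theta_1$, $s=s_n(\theta_1)$ and $\nu=\nu_n(\theta_1)$. In the singular range use the weight

$$\varpi=\delta^{-2}+n^{1/2}\delta^{-6/5}.$$

By Lemmas 4.1(iii) and 5.1,

$$\|V_0\|\le C,\qquad\|P+V_0\|\le Cn^{-1/2}.$$

The line $\operatorname{Im}\xi=\operatorname{Im}\varsigma$ is at distance at least $M/n$ from $iY$. So

$$\frac1n\int\varpi+\frac1{n^2}\sup\varpi\le C\Big(\frac1M+n^{-3/10}\Big).$$

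These constants do not depend on $M$. By Lemma 5.2, we can fix $M$ so that $\|Q\|\|P\|\le\frac12$ and $\|Q\|\|V_0\|\le\frac12$ throughout the singular range, for large $n$. Then (5.3) holds up to $\varsigma=i(Y-M/n)$, and we now take that value.

Let $\mathbf M^0$ be the matrix (5.2) with $P$ replaced by $-V_0$. Since $\|e_{\pm n}\|_\varpi^2\le Cn$, the resolvent identity gives

$$\mathbf M_{-+}=\mathbf M^0_{-+}+O(n^{-1/2}).\tag{6.1}$$

By (4.2), multiplication by $V_0$ strictly lowers frequencies. So the Neumann series for $\mathbf M^0_{-+}$ is a finite sum over chains $n=l_0>l_1>\dots>l_N=-n$, $N\ge1$:

$$
\mathbf M^0_{-+}=-\frac{e^{-2M}}{2n}\sum\ \prod_{i=1}^N\frac{9\,(l_{i-1}-l_i)}{100}\ \prod_{i=1}^{N-1}\frac1{(n-l_i+s-\nu)(n+l_i+s+\nu)} .
$$

If $s=\nu=0$, every term of the sum is positive. In our case $s,\nu=O(1/n)$, so each term has argument of modulus at most $Cn^{-1}\sum_{l=1}^{2n}l^{-1}$. For large $n$, every term therefore has positive real part. Keeping only the term with $N=1$ gives

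$$|\mathbf M^0_{-+}|\ge\tfrac9{100}e^{-2M}.$$

By (5.3) and (6.1),

$$|r_n(\theta_1)|\,e^{2nY-2M}\ge\tfrac9{100}e^{-2M}-Cn^{-1/2}.$$

Since $M$ is fixed, the proposition follows. ∎

## 7. Spectral instability

### Proof of Theorem 2

**The curves.** Let $\theta=i\vartheta$ with $\vartheta\in[-A,A]$, and let $\varsigma=0$. The contour is then the real axis, $\rho$ is positive and $\omega$ is imaginary.

For real $s,\nu$, the choice $\tilde F=\bar F$ gives $\tilde f=\bar f$, and (5.1) is real. So $\mathbf M$ is Hermitian. The contraction that defines $(s_n,\nu_n)$ therefore preserves real pairs, and $s_n(i\vartheta)$ and $\nu_n(i\vartheta)$ are real. Put

$$\alpha_n=\frac{(n+s_n)^2}{K(i\vartheta)^2},\qquad\mu_n=\tau_0\vartheta\alpha_n+n+\nu_n+\frac{\omega(2\pi)}{2\pi i}.$$

These functions are real-valued and real-analytic, and have the stated asymptotics. As $F$ ranges over $H_n$, the function $\varphi=e^{i\vartheta\alpha_n\tau}f$ ranges over the $H^1_{\rm loc}$ functions with multiplier $e^{2\pi i\mu_n}$.

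**Nonzero coupling gives instability.** Suppose $r=r_n(i\vartheta)\ne0$. Keep $\alpha_n$, $\mu_n$ and the change of variables fixed, and put $\lambda=i\vartheta\alpha_n+z$. Equation (2.2) becomes $(T+zP_1+z^2P_2)F=0$, where

$$\langle P_1F,\tilde F\rangle=\frac1{2\pi}\int mj\,(f\tilde f_u-f_u\tilde f)\,du,\qquad\langle P_2F,\tilde F\rangle=\frac1{2\pi}\int mj^2f\tilde f\,du .$$

Take $\varpi=1$. Since $\rho=m\xi'$,

$$\langle P_1F,\tilde F\rangle=\frac1{2\pi}\int j\,(F\,\partial_t\tilde F-\tilde F\,\partial_tF)\,du+O(\|F\|_{L^2}\|\tilde F\|_{L^2}).$$

Thus $\|P_1\|\le Cn$, $\|P_2\|\le C$, and

$$\Pi P_1\Pi=-2in\tau_0\operatorname{diag}(1,-1)+O(1).$$

Since $\|Q\|\le C/n$, the reduction (5.2) applies with $P+zP_1+z^2P_2$ in place of $P$, for $|z|\le c$. It gives a uniformly bounded holomorphic matrix $\mathbf M(z)$, with

$$\mathbf M'(0)=\tfrac1{2n}\Pi(1+PQ)^{-1}P_1(1+QP)^{-1}\Pi=-i\tau_0\operatorname{diag}(1,-1)+O(1/n).$$

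The matrix $\mathbf M(0)$ is Hermitian with zero diagonal. Hence

$$\mathbf M(z)=\begin{pmatrix}-i\tau_0z&\bar r\\ r&i\tau_0z\end{pmatrix}+O\Big(\frac{|z|}n+|z|^2\Big).$$

For $|z|\le2|r|/\tau_0$, this and (5.4) give

$$\det\mathbf M(z)=\tau_0^2z^2-|r|^2+O(|r|^2/n).$$

By Rouché's theorem there is an isolated zero $z=\tau_0^{-1}|r|\,(1+O(1/n))$. It gives a nonzero solution of (2.2) with

$$\lambda=i\vartheta\alpha_n+\tau_0^{-1}|r_n(i\vartheta)|\,\big(1+O(1/n)\big),\qquad\operatorname{Re}\lambda>0.\tag{7.1}$$

After conjugation by $e^{i\mu u}$, (2.2) defines a Fredholm operator $H^1\to H^{-1}$ on periodic functions. It is holomorphic in $\lambda$ and continuous in $(\alpha,\mu)$. The isolated eigenvalue (7.1) therefore persists for nearby pairs, by the operator Rouché theorem [GS].

**Counting zeros.** Map $\mathcal O$ conformally onto the unit disc, sending $\theta_1$ to $0$. The segment $[-iA,iA]$ is sent into a disc of radius $\varrho<1$, independent of $n$. Suppose $r_n$ has $N_n$ zeros on the segment. Jensen's formula, (5.4) and Proposition 6.1 give

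$$\tfrac1{20}e^{-2nY}\le|r_n(\theta_1)|\le\varrho^{N_n}.$$

Hence $N_n\le Cn$.

Finally, apply the two-constants theorem in $\mathcal O\setminus[-iA,iA]$. It gives $|r_n(\theta_1)|\le\max_\vartheta|r_n(i\vartheta)|^{c}$, so this maximum is at least $e^{-Cn}$. Together with (5.4) and (7.1), this proves the bounds on $\lambda$. ∎

### Proof of Theorem 1

Let $\mathcal U$ be the interior of the set of unstable pairs. Apply Theorem 2 with $A=2$. We have

$$K(i\vartheta)=\frac1{2\pi}\int_0^{2\pi}m^{-1/2}(j+\vartheta^2j^2)^{1/4}\,du .$$

For $\vartheta>0$, this function is strictly increasing, while $\vartheta^{-1/2}K(i\vartheta)$ is strictly decreasing.

**(a)** The second monotonicity gives $\mu_n(2)-\mu_n(1)\ge cn^2$. So for any $\mu$, at least $cn^2-1$ values $\vartheta\in[1,2]$ satisfy $\mu_n(\vartheta)\in\mu+\mathbb Z$. At most $Cn$ of them are exceptional. For every large $n$ there is therefore $\alpha\asymp n^2$ with $(\alpha,\mu)\in\mathcal U$.

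**(b)** Fix $A_1,A_2$ with $K(2i)^{-2}<A_1<A_2<K(i)^{-2}$. For large $n$, the range of $\alpha_n$ contains $[A_1n^2,A_2n^2]$. So this interval contains at most $Cn$ exceptional numbers $\alpha$.

Take $n=\lceil q^l\rceil$, $l\in\mathbb N$, where $1<q<(A_2/A_1)^{1/2}$. These intervals cover a half-line. Summing the geometric series gives the bound $C\sqrt R$. ∎

## 8. Nonlinear instability

We use two standard facts about the Dirichlet–Neumann operator on $\mathbb T$ (see [La, Ch. 3], [Ta, Ch. 7] and [BMV2]).

1. $G=G(\eta_*)$ is a nonnegative self-adjoint classical elliptic pseudodifferential operator of order one.
2. For large $s$, the map $(\eta,\psi)\mapsto G(\eta)\psi$ is smooth from a neighbourhood of $U_*$ in $\mathbf H^s$ to $H^1$.

Let $\mathcal L$ be the linearization of (1.1) at $U_*$. Let $X$ be the Hilbert space of perturbations with norm $\|\zeta\|_{H^{-1/4}}+\|\varphi\|_{H^{1/4}}$. Then $\mathbf H^1\subset X\subset\mathbf H^{-1}$.

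**Lemma 8.1.** $\mathcal L$ generates a group on $X$. If it has a growing mode, then it has an eigenvalue $\lambda_*$ of maximal real part $\kappa>0$, with a smooth eigenfunction. Moreover $\|e^{t\mathcal L}\|\le Ce^{5\kappa t/4}$ for $t\ge0$.

*Proof.* Let $\mathsf A=(a^{-1/2}(G+1)a^{-1/2})^{1/4}$. This is a positive elliptic pseudodifferential operator of order $\frac14$. Put $\Omega=\mathsf Aa\mathsf A$. The operators $\mathsf A^{-1}G\mathsf A^{-1}$ and $\Omega$ have the same principal symbol, so their difference has order $-\frac12$.

Write $\mathsf Ap\partial_x\mathsf A^{-1}=\mathsf S+\mathsf E$, with $\mathsf S$ skew-symmetric and $\mathsf E$ symmetric of order $0$. Taking adjoints gives $\mathsf A^{-1}\partial_xp\mathsf A=\mathsf S-\mathsf E$. In the unknowns $(\mathsf A^{-1}\zeta,\mathsf A\varphi)\in L^2\times L^2$, the generator of (1.2) is therefore $\mathcal S+\mathsf E\mathbf D$ plus a compact operator, where

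$$\mathcal S=\mathsf S+\Omega\mathbf J,\qquad\mathbf J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\mathbf D=\begin{pmatrix}-1&0\\0&1\end{pmatrix}.$$

The operator $\mathcal S$ is skew-symmetric of order one, so its closure generates a unitary group.

Let $\mathcal C=\frac12\Omega^{-1}\mathsf E\,\mathbf J\mathbf D$, which has order $-\frac12$. Since $\mathbf J\mathbf D=-\mathbf D\mathbf J$, we have $[\mathcal S,\mathcal C]=-\mathsf E\mathbf D$ modulo compact operators. Also

$$e^{-\mathcal C}\mathcal Se^{\mathcal C}=\mathcal S+\int_0^1e^{-r\mathcal C}[\mathcal S,\mathcal C]e^{r\mathcal C}\,dr .$$

So conjugation by $e^{\mathcal C}$ turns the generator into $\mathcal S$ plus a compact operator.

It follows that $\mathcal L$ generates a group with essential growth bound $0$. By [EN, IV.2.11–2.12], the spectrum in each half-plane $\operatorname{Re}\lambda\ge\epsilon>0$ consists of finitely many eigenvalues of finite multiplicity, and the growth bound equals $\kappa$.

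The eigenspace of $\lambda_*$ is finite dimensional and invariant under translations in $y$. So it consists of trigonometric polynomials in $y$. Their coefficients are smooth by (2.2). ∎

### Proof of Theorem 3

We use interpolation in the manner of [FSV]. Let $w_1(t)$ be a nonzero real solution of the linearized equation, obtained as the real part of an eigenmode of $\lambda_*$. Put $U_1=w_1(0)$.

The orbit $\mathcal M$ is a smooth embedded surface in $X$ consisting of equilibria. So its tangent plane $\mathcal T$ at $U_*$ lies in $\ker\mathcal L$. Since $\lambda_*\ne0$,

$$\|w_1(t)\|_X\asymp\operatorname{dist}_X(w_1(t),\mathcal T)\asymp e^{\kappa t}.$$

The difference $w=U-U_*$ satisfies $w_t=\mathcal Lw+\mathcal N(w)$. For some fixed $s_0\ge1$, we have $\|\mathcal N(w)\|_X\le C\|w\|_{\mathbf H^{s_0}}^2$ when $\|w\|_{\mathbf H^{s_0}}$ is small. Put $s_1=4s_0+3$.

Suppose $U$ stays within $\mathbf H^{s_1}$-distance $\varepsilon_0\le1$ of $\mathcal M$. As long as $\|w\|_X\le1$, we then have $\|w\|_{\mathbf H^{s_1}}\le C$. Interpolation between $\mathbf H^{-1}$ and $\mathbf H^{s_1}$ gives $\|w\|_{\mathbf H^{s_0}}\le C\|w\|_X^{3/4}$. So, while $\|w\|_X$ is small,

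$$\|\mathcal N(w)\|_X\le C\|w\|_X^{3/2}.$$

Duhamel's formula, Lemma 8.1 and a continuity argument give

$$\|w(t)-\varepsilon w_1(t)\|_X\le C(\varepsilon e^{\kappa t})^{3/2}\qquad\text{as long as }\varepsilon e^{\kappa t}\le\varepsilon_1,$$

for any small $\varepsilon_1$. The constants do not depend on $\varepsilon$, $\varepsilon_0$ or $\varepsilon_1$. At time $t=\kappa^{-1}\log(\varepsilon_1/\varepsilon)$,

$$\operatorname{dist}_X(U,\mathcal M)\ge\operatorname{dist}_X(w,\mathcal T)-C\|w\|_X^2\ge c\varepsilon_1-C\varepsilon_1^{3/2}.$$

Fix $\varepsilon_1$ so that the right side is positive. The left side is at most $C\varepsilon_0$, so choosing $\varepsilon_0$ small gives a contradiction. ∎

## References

- **[ABZ]** T. Alazard, N. Burq, C. Zuily, Cauchy theory for the gravity water waves system with non-localized initial data, *Ann. Inst. H. Poincaré C* 33 (2016).
- **[Ag]** S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations*, Princeton, 1982.
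- **[AT]** C. J. Amick, J. F. Toland, On periodic water-waves and their convergence to solitary waves in the long-wave limit, *Phil. Trans. R. Soc. A* 303 (1981).
- **[BCMV]** M. Berti, L. Corsi, A. Maspero, P. Ventura, Infinitely many isolas of modulational instability for Stokes waves, arXiv:2405.05854.
- **[Be]** M. Berti, Long time dynamics of space periodic water waves, arXiv:2512.22115.
- **[BM]** T. J. Bridges, A. Mielke, A proof of the Benjamin–Feir instability, *Arch. Ration. Mech. Anal.* 133 (1995).
- **[BMR]** M. Berti, A. Maspero, A. M. Radakovic, McLean resonances and 3d spectral instability of Stokes waves, arXiv:2607.01939.
- **[BMV1]** M. Berti, A. Maspero, P. Ventura, Full description of Benjamin–Feir instability of Stokes waves in deep water, *Invent. Math.* 230 (2022).
- **[BMV2]** M. Berti, A. Maspero, P. Ventura, On the analyticity of the Dirichlet–Neumann operator and Stokes waves, *Rend. Lincei Mat. Appl.* 33 (2022).
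- **[CNS1]** R. P. Creedon, H. Q. Nguyen, W. A. Strauss, Proof of the transverse instability of Stokes waves, *Ann. PDE* 11 (2025); arXiv:2312.08469.
- **[CNS2]** R. P. Creedon, H. Q. Nguyen, W. A. Strauss, Transverse instability of Stokes waves at finite depth, arXiv:2408.07169.
- **[CS]** G. Chen, Q. Su, Nonlinear modulational instability of the Stokes waves in 2D full water waves, *Comm. Math. Phys.* 402 (2023).
- **[DMP]** S. Dyachenko, R. Marangell, D. E. Pelinovsky, Recurrent bifurcations of stability spectra for steep Stokes waves in a deep fluid, arXiv:2604.12269.
- **[DP]** S. Dyachenko, D. E. Pelinovsky, Bifurcations of unstable eigenvalues for Stokes waves derived from conserved energy, arXiv:2503.15713.
- **[EN]** K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.
- **[FSV]** S. Friedlander, W. Strauss, M. Vishik, Nonlinear instability in an ideal fluid, *Ann. Inst. H. Poincaré C* 14 (1997).
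- **[Ga]** M. G. Gasymov, Spectral analysis of a class of second-order non-self-adjoint differential operators, *Funct. Anal. Appl.* 14 (1980).
- **[Gr]** A. Grigis, Estimations asymptotiques des intervalles d'instabilité pour l'équation de Hill, *Ann. Sci. École Norm. Sup.* 20 (1987).
- **[GS]** I. C. Gohberg, E. I. Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouché, *Math. USSR Sb.* 13 (1971).
- **[HY]** V. M. Hur, Z. Yang, Unstable Stokes waves, *Arch. Ration. Mech. Anal.* 247 (2023).
- **[JRSY]** Z. Jiao, L. M. Rodrigues, C. Sun, Z. Yang, Small-amplitude finite-depth Stokes waves are transversally unstable, arXiv:2409.01663.
- **[KN]** G. Keady, J. Norbury, On the existence theory for irrotational water waves, *Math. Proc. Cambridge Philos. Soc.* 83 (1978).
- **[La]** D. Lannes, *The Water Waves Problem*, AMS, 2013.
- **[Le]** H. Lewy, A note on harmonic functions and a hydrodynamical application, *Proc. Amer. Math. Soc.* 3 (1952).
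- **[Mc]** J. W. McLean, Instabilities of finite-amplitude water waves, *J. Fluid Mech.* 114 (1982).
- **[NS]** H. Q. Nguyen, W. A. Strauss, Proof of modulational instability of Stokes waves in deep water, *Comm. Pure Appl. Math.* 76 (2023).
- **[Po]** J. Pöschel, Hill's potentials in weighted Sobolev spaces and their spectral gaps, *Math. Ann.* 349 (2011).
- **[Ta]** M. E. Taylor, *Partial Differential Equations II*, Springer, 1996.
- **[WK]** M. I. Weinstein, J. B. Keller, Asymptotic behavior of stability regions for Hill's equation, *SIAM J. Appl. Math.* 47 (1987).
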